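\documentclass{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\fail}{\textbf{Fail}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}

\title{Approximate Counting Implies Exactly Uniform Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every self-reducible problem with a fully polynomial randomized approximation scheme has an \emph{exactly uniform} sampler that runs in expected polynomial time. The classical reduction of Jerrum, Valiant and Vazirani gives exact uniformity only from deterministic approximation schemes, and almost uniformity from randomized ones. Our reduction uses the counter as a black box and fair bits as its only other randomness. For solutions of length $\ell$ it makes $O(\ell\log\ell)$ calls to the counter in expectation, which is optimal up to the logarithmic factor. It also handles weighted solutions.

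Fichtenberger, Gao and Peng proved that, for cliques in the sublinear-time regime, approximate counting is equivalent to exactly uniform sampling, and contrasted this with the polynomial-time regime. Our result removes the contrast. It also shows that a copy of any fixed subgraph $H$ can be sampled exactly uniformly in the time needed to detect a colorful copy of $H$, up to polylogarithmic factors and the time to read the graph. Finally, we prove that no black-box reduction can achieve polynomial worst-case time, and that none can work without self-reducibility.
\end{abstract}

\section{Introduction}

\emph{If we can count the solutions of a problem approximately, can we draw one of them exactly uniformly?} For self-reducible problems, Jerrum, Valiant and Vazirani~\cite{JVV86} gave two answers. A deterministic approximation scheme yields an exactly uniform sampler. A fully polynomial randomized approximation scheme (FPRAS) yields a sampler that is \emph{almost} uniform. The loss in the second statement has a simple cause. A randomized counter sometimes errs, in an unknown way, and its errors cannot be recognized. Repetition makes the resulting bias small, but never zero.

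In this paper, we remove this bias. Our starting point is the work of Fichtenberger, Gao and Peng~\cite{FGP20}. They showed that for cliques in the sublinear-time regime, approximate counting is equivalent to \emph{exactly} uniform sampling, and they pointed out that the polynomial-time theory offers only the weaker equivalence. We prove that the stronger equivalence holds for every self-reducible problem.

We work in a query model that isolates what a randomized counter provides. Let $\ell\ge2$ and $b\ge0$ be integers, and let $w\colon\{0,1\}^\ell\to\{0,1,\dots,2^b\}$ be a weight function that is not identically zero. For a string $x$ of length at most $\ell$, let $Z(x)$ be the total weight of the strings with prefix $x$. Let $Z$ be the total weight of all strings. The goal is to output each $y$ with probability $\pi(y)=w(y)/Z$. Uniform sampling is the case $b=0$. The algorithm may make the following queries:
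\begin{description}
\item[weight query] for any $y\in\{0,1\}^\ell$, the algorithm obtains $w(y)$;
\item[count query] for any prefix $x$, the algorithm obtains a fresh independent sample from a distribution $\mathcal D_x$ on the nonnegative rationals. With probability at least $3/4$, the sample lies in $[(1-\varepsilon)Z(x),(1+\varepsilon)Z(x)]$, where $\varepsilon=1/(4\ell)$.
\end{description}
The distributions $\mathcal D_x$ are unknown and otherwise arbitrary. A weight query corresponds to checking a solution, and a count query to running an FPRAS with fresh random bits.

\subparagraph{Exact sampling in polynomial time}
Exact (or \emph{perfect}) samplers have mostly been obtained from additional structure, for instance by coupling from the past~\cite{PW96} or by partial rejection sampling~\cite{GJL19}. Bellare, Goldreich and Petrank~\cite{BGP00} sample NP witnesses exactly uniformly with an error-free NP oracle. A recent problem-specific result is an exact sampler for contingency tables~\cite{Ope26}.

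The closest earlier work is that of G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP24}. They make an approximate sampler exact with the help of a slow algorithm that computes its output distribution and is invoked only rarely. They apply this to Markov chains with a spectral gap, and also to bipartite perfect matchings by way of the algorithm of Jerrum, Sinclair and Vigoda~\cite{JSV04}. To the best of our knowledge, it was not known that an arbitrary FPRAS for a self-reducible problem suffices.

\subparagraph{Exact sampling of subgraphs}
The sampler of~\cite{FGP20} returns a uniform copy of a fixed graph $H$ in a graph with $m$ edges in expected time $\tilde O(m^{\rho(H)}/\#H)$.\footnote{The notation $\tilde O$ hides factors that depend only on $H$ and factors polylogarithmic in the number of vertices.} Here $\rho(H)$ is the fractional edge-cover number and $\#H$ is the number of copies. This matches the counting algorithm of Assadi, Kapralov and Khanna~\cite{AKK19}. When there are few copies, the bound can be much larger than the time needed to detect one. For that regime, Dell, Lapinskas and Meeks~\cite{DLM22} reduced approximate counting and \emph{almost} uniform sampling to colorful detection.

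\subsection{Our Results}

Our main result completes the equivalence of~\cite{JVV86}.

\begin{theorem}\label{thm:equiv}
For every self-reducible relation, the following are equivalent.
\begin{enumerate}
\item[(a)] A randomized polynomial-time algorithm approximates the number of solutions within a polynomial factor, with probability at least $3/4$.
\item[(b)] The number of solutions has an FPRAS.
\item[(c)] On every instance $I$ that has a solution, one can sample within total variation distance $\eta$ of the uniform distribution on solutions, in time polynomial in $|I|$ and $1/\eta$.
\item[(d)] On every instance $I$ that has a solution, one can sample a solution \emph{exactly} uniformly in expected time polynomial in $|I|$, using fair random bits.
\end{enumerate}
\end{theorem}

The equivalence of (a), (b) and (c) is known~\cite{JVV86,SJ89}. The new implication is from (b) to (d). It follows from a quantitative statement that we prove in Section~\ref{sec:sampler}.

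\begin{theorem}\label{thm:main}
There is an algorithm that, given $\ell$, $b$ and access to weight and count queries, outputs each $y\in\{0,1\}^\ell$ with probability exactly $w(y)/Z$. In expectation it makes $O(\ell\log\ell+b)$ count queries and $O(1)$ weight queries. It uses only fair random bits, and its expected running time is polynomial in $\ell$, $b$ and the maximum bit length of an answer.
\end{theorem}

For $b=0$, this is the number of calls that the standard reduction uses to reach a constant total variation error. It is also optimal up to the factor $\log\ell$: if there is a single, uniformly random solution and all answers are exact, then each query reveals at most one bit.

Theorem~\ref{thm:main} applies to any Gibbs distribution with efficiently computable rational weights whose partition function has an FPRAS under partial assignments. It also gives exactly uniform samplers for the words of a given length accepted by a nondeterministic finite automaton or generated by a context-free grammar. Both counting problems have an FPRAS~\cite{ACJR21,MdC24}, and both are closed under fixing a prefix.

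Since the overhead is small, the theorem is also useful for problems that are already in polynomial time. In \emph{colorful $H$-detection} we are given a graph whose vertices are partitioned into classes $(V_i)_{i\in V(H)}$. We must decide whether some embedding of $H$ maps every $i$ into $V_i$.

\begin{theorem}\label{thm:subgraph}
Fix a graph $H$. Suppose that a randomized algorithm with error probability at most $1/3$ solves colorful $H$-detection in time $D(n,m)$ on graphs with at most $n$ vertices and $m$ edges. Then, in any such graph with $\#H>0$, a copy of $H$ can be sampled exactly uniformly in expected time $\tilde O(D(n,m)+n+m)$.
\end{theorem}

Our reduction has unbounded worst-case running time, and it counts the solutions of subproblems. We show in Section~\ref{sec:lower} that both features are necessary.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] Let $b=0$. Suppose that an algorithm makes at most $q$ weight and count queries in every execution. Suppose that on every input it fails with probability at most $1/2$, and that its output is exactly uniform conditioned on not failing. Then $q\ge(2^\ell-1)/4$.
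\item[(ii)] Let $\ell\ge6$ be even, and let $S\subseteq\{0,1\}^\ell$ be an unknown set of known size $M=2^{\ell/2}$. An algorithm may test membership in $S$. For any $k\ge1$ it may also draw, in one query, a sample from a distribution $\mu_k$ on $S$ that satisfies $|M\mu_k(y)-1|\le2^{-k}$ for all $y\in S$. If the algorithm outputs an exactly uniform element of $S$ for all such $S$ and $(\mu_k)_{k\ge1}$, then on some input it makes more than $M/20$ queries in expectation.
\end{enumerate}
\end{theorem}

By part (ii), even an exact count and arbitrarily accurate samples do not yield an exact sampler in a black-box way when subproblems are not available.

\subparagraph{Techniques}
As in~\cite{JVV86}, we choose the bits of a solution one by one according to estimated counts, and then apply a rejection step based on an estimate $s$ of $Z$. Two kinds of error can occur.

Errors at nonempty prefixes lower the probability of a solution $y$ by an unknown factor. After $y$ has been drawn, we can flip a coin whose bias is this loss by repeating the queries along $y$. A Bernoulli factory~\cite{KO94,NP05} then cancels the loss. Eden, Narayanan and T\v{e}tek~\cite{ENT23} used such a step to sample an edge exactly, given a correct constant-factor estimate of the number of edges.

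The main difficulty is that $s$ itself may be far too small. This can distort the probabilities of all solutions by exponential factors. We therefore draw a second estimate, which almost always exposes a bad $s$. Estimates are bad so rarely that we can then afford brute force; a rare slow branch is also the basis of~\cite{GLMP24}. The remaining problem is the case in which a bad $s$ is \emph{not} exposed. Our key observation is that, for each fixed bad value of $s$, this case is exponentially less likely than the exposed one. The brute-force branch can therefore return a deliberately biased sample whose bias cancels that of the unexposed case. Neither bias is ever computed.

\subparagraph{Future Work}
We do not know whether the factor $\log\ell$ in Theorem~\ref{thm:main} is needed. Also, fixing a prefix decreases the number of solutions. Theorem~\ref{thm:main} therefore does not by itself transfer sublinear bounds that improve as $\#H$ grows, and we do not prove such a transfer here.

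\section{Preliminaries}

We put $L=\ell+b$, so that $1\le Z\le2^L$. An estimate of $Z(x)$ is \emph{accurate} if it lies in $[(1-\varepsilon)Z(x),(1+\varepsilon)Z(x)]$. The procedure $\textsc{Estimate}(x,\delta)$ returns the median of $2\lceil4\ln(1/\delta)\rceil+1$ count queries on $x$. By Hoeffding's inequality, the result is accurate with probability at least $1-\delta$.

A \emph{coin} is a randomized procedure that returns $0$ or $1$ and uses fresh randomness in each call. Its \emph{bias} is the probability of returning $1$. A coin with a known rational bias can be simulated exactly with $O(1)$ fair bits in expectation, by comparing a uniform real number with the bias digit by digit. All random choices below have known rational probabilities.

We use Wald's identity in the following form. If each call of a procedure has expected cost at most $c$, and the decision to make a call depends only on the past, then the expected total cost is at most $c$ times the expected number of calls.

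\subparagraph{Self-reducibility}
We use the notion of~\cite{JVV86}, over the binary alphabet.

\begin{definition}\label{def:sr}
A polynomial-time decidable relation between instances and solutions is \emph{self-reducible} if the following holds. All solutions of an instance $I$ have the same polynomially bounded length $\ell(I)$. If $\ell(I)>0$, there is a block length $1\le\sigma(I)\le\ell(I)$ with $\sigma(I)=O(\log|I|)$, and for each $u\in\{0,1\}^{\sigma(I)}$ there is an instance $\psi(I,u)$ of size at most $|I|$, such that $uv$ solves $I$ if and only if $v$ solves $\psi(I,u)$. The functions $\ell$, $\sigma$ and $\psi$ are computable in polynomial time.
\end{definition}

\subparagraph{Counting with a detection oracle}
A \emph{colorful independence query} to a $k$-uniform hypergraph specifies disjoint vertex sets $X_1,\dots,X_k$. It asks whether some hyperedge has one vertex in each of them. The following result is needed only for Theorem~\ref{thm:subgraph}.

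\begin{lemma}[\cite{DLM22}]\label{lem:dlm}
Fix $k$. The number of hyperedges of a $k$-uniform hypergraph on $N$ vertices can be estimated within a factor $1\pm\varepsilon$, with probability at least $9/10$, using $\varepsilon^{-2}\log^{O(1)}N$ colorful independence queries and $\varepsilon^{-2}N\log^{O(1)}N$ additional time.
\end{lemma}

\section{Sampling Exactly from Approximate Counts}\label{sec:sampler}

We first describe two operations on coins of unknown bias. We then give a sampler that is exact if its estimate of $Z$ is not too small, and finally we remove this condition.

\subsection{Rescaling an Unknown Coin}

The procedure \textsc{Multiply} is a variant of Huber's linear Bernoulli factories~\cite{Hub16,Hub17}. We include a proof because we need its cost to be bounded for \emph{every} bias, including those for which its output is meaningless.

\begin{algorithm}[ht]
\caption{Multiplying the bias of a coin $\K$ by a rational $C\ge1$}
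\begin{algorithmic}[1]
\Procedure{Race}{$\K,B$}
\Loop
\State with probability $1/(1+B)$, \Return $0$
\State flip $\K$; if it shows $1$, \Return $1$
\EndLoop
\EndProcedure
\Procedure{Multiply}{$\K,C$}
\State $i\gets1$
\For{$j=1,2,\dots$}
\State $B_j\gets 2Cj/(j+1)$
\While{$0<i<(j+1)^3$}
\State if $\textsc{Race}(\K,B_j)=1$ then $i\gets i-1$, else $i\gets i+1$
\EndWhile
\State if $i=0$, \Return $1$
\State with probability $1-\bigl(1-(j+1)^{-2}\bigr)^i$, \Return $0$ \label{line:kill}
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:multiply}
Let $\K$ have bias $p\in[0,1]$. Then $\textsc{Multiply}(\K,C)$ takes $O(C)$ steps, and hence $O(C)$ flips of $\K$, in expectation. If $Cp\le1/2$, it returns $1$ with probability exactly $Cp$.
\end{lemma}

\begin{proof}
A call to $\textsc{Race}(\K,B)$ takes at most $1+B$ iterations in expectation and returns $1$ with probability $Bp/(1+Bp)$. Note that $C=B_1\le B_j<2C$.

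We call the $j$-th iteration of the outer loop \emph{stage} $j$. In this stage, $i$ performs a random walk with a fixed bias on $\{0,\dots,t\}$, where $t=(j+1)^3$, until it reaches an endpoint. If the walk moves up with probability at least $1/2$, then $i^2$ grows by at least $1$ in expectation at each step. Otherwise the same holds for $(t-i)^2$. Both quantities lie in $[0,t^2]$, so the stage has at most $t^2$ steps in expectation.

Line~\ref{line:kill} is reached only with $i=(j+1)^3$, so the procedure passes it with probability at most $e^{-(j+1)}$. The expected number of calls to \textsc{Race} is thus at most $2^6+\sum_{j\ge2}e^{-j}(j+1)^6=O(1)$. This proves the cost bound, and shows that the procedure halts almost surely.

Now let $Cp\le1/2$. Consider the process that equals $(B_jp)^i$ while the procedure runs and equals the output once it has halted, with the convention $0^0=1$. It starts at $Cp$ and stays in $[0,1]$. We claim that it is a martingale. With $z=B_jp$, a step of the walk preserves its expectation because
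\[
\frac{z}{1+z}\,z^{i-1}+\frac1{1+z}\,z^{i+1}=z^i .
\]
When $i=0$, the process already equals the output $1$. Finally, $1-(j+1)^{-2}=B_j/B_{j+1}$. Hence Line~\ref{line:kill} replaces $(B_jp)^i$ by $(B_{j+1}p)^i$ with probability $(B_j/B_{j+1})^i$, and by $0$ otherwise. This also preserves the expectation. By bounded convergence, the expected output is $Cp$.
\end{proof}

The procedure $\textsc{Invert}(\K)$ draws $J\ge0$ with $\Pr[J=j]=2^{-j-1}$, calls $\textsc{Multiply}(\K,2)$ independently $J$ times, and returns $1$ if and only if all calls return $1$.

\begin{lemma}\label{lem:invert}
Let $\K$ have bias $p\in[0,1]$. Then $\textsc{Invert}(\K)$ flips $\K$ an expected $O(1)$ times. If $p\le1/4$, it returns $1$ with probability exactly $1/(2(1-p))$.
\end{lemma}

\begin{proof}
We have $\E[J]=1$ and $\sum_{j\ge0}2^{-j-1}(2p)^j=1/(2(1-p))$. Both claims now follow from Lemma~\ref{lem:multiply}.
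\end{proof}

\subsection{Sampling with a Safe Scale}

We call a rational number $s\ge1$ a \emph{scale}, and we call it \emph{safe} if $s\ge Z/4$.

For a prefix $x$ of length less than $\ell$, the procedure $\textsc{Split}(x)$ computes $a_i=\textsc{Estimate}(xi,1/(8\ell))$ for $i=0,1$. It returns the probabilities $r_i=a_i/(a_0+a_1)$, or $r_0=r_1=1/2$ if $a_0=a_1=0$. For $y\in\{0,1\}^\ell$, let $\Phi_y$ be the random variable obtained by calling $\textsc{Split}(y_1\cdots y_{j-1})$ for $j=1,\dots,\ell$ and multiplying the $\ell$ values $r_{y_j}$. One sample of $\Phi_y$ costs $O(\ell\log\ell)$ count queries.

For a rational $t>0$, the coin $\textsc{Loss}(y,t)$ draws a fresh sample of $\Phi_y$ and returns $1$ with probability $\max\{0,1-\Phi_y/t\}$.

\begin{algorithm}[ht]
\caption{One attempt at scale $s$}
\begin{algorithmic}[1]
\Procedure{Attempt}{$s$}
\State $y\gets$ the empty string, $\varphi\gets1$
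\For{$j=1,\dots,\ell$}
\State $(r_0,r_1)\gets\textsc{Split}(y)$, and draw a bit $i$ with probability $r_i$
\State $y\gets yi$, $\varphi\gets\varphi\cdot r_i$
\EndFor
\State $t\gets w(y)/(8s)$; if $t=0$, \Return \fail
\State with probability $1-\min\{1,t/\varphi\}$, \Return \fail \label{line:reject}
\State if $\textsc{Invert}(\textsc{Loss}(y,t))=1$, \Return $y$ \label{line:invert}
\State \Return \fail
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:attempt}
For every scale $s$, $\textsc{Attempt}(s)$ makes one weight query and an expected $O(\ell\log\ell)$ count queries, and it never returns a string of weight zero. If $s$ is safe, it returns each $y$ with probability exactly $w(y)/(16s)$.
\end{lemma}

\begin{proof}
The first sentence follows from the description and Lemma~\ref{lem:invert}. For the second, fix $y$ with $w(y)>0$, and let $t=w(y)/(8s)$.

The loop calls \textsc{Split} at most once on each prefix, so we may draw the results for all prefixes in advance. Given these results, the loop ends at $y$ with probability $\Phi_y$, and in that case $\varphi=\Phi_y$. The probability of ending at $y$ and passing Line~\ref{line:reject} is therefore
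\[
\E[\min\{\Phi_y,t\}]=t\,(1-\delta_y),\qquad\text{where }\ \delta_y=\E[\max\{0,1-\Phi_y/t\}].
\]
The number $\delta_y$ is exactly the bias of $\textsc{Loss}(y,t)$.

With probability at least $3/4$, all $2\ell$ estimates that determine $\Phi_y$ are accurate. In that case the product telescopes, and
\[
\Phi_y\ge\prod_{j=1}^\ell\frac{(1-\varepsilon)Z(y_1\cdots y_j)}{(1+\varepsilon)Z(y_1\cdots y_{j-1})}
\ge(1-2\varepsilon)^\ell\,\frac{w(y)}{Z}\ge\frac{w(y)}{2Z}\ge t .
\]
The last step uses that $s$ is safe. Hence $\delta_y\le1/4$. Line~\ref{line:invert} uses fresh randomness, so by Lemma~\ref{lem:invert} it accepts with probability $1/(2(1-\delta_y))$. Altogether, $y$ is returned with probability $t/2=w(y)/(16s)$.
\end{proof}

\subsection{Correcting an Unsafe Scale}

Let $\beta=2^{-L-2}$. The procedure \textsc{Scale} calls \textsc{Estimate} on the empty prefix with error probability $\beta$, and returns the maximum of the result and $1$. It makes $O(L)$ count queries. Since $Z\ge1$ and $\varepsilon\le1/4$,
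\begin{equation}\label{eq:scale}
\Pr\bigl[\,3Z/4\le\textsc{Scale}\le5Z/4\,\bigr]\ge1-\beta .
\end{equation}

We use two further coins.
\begin{itemize}
\item The coin $\textsc{Confirm}(s)$ makes a fresh call to \textsc{Scale} and returns $1$ if the result is at most $2s$. We denote its bias by $\theta_s$.
\item The coin $\textsc{Excess}(s,y)$ performs three independent experiments. It returns $1$ if $\textsc{Confirm}(s)$ returns $1$, $\textsc{Attempt}(s)$ returns $y$, and $\textsc{Invert}(\textsc{Confirm}(s))$ returns $1$.
\end{itemize}

\begin{algorithm}[ht]
\caption{One round of the exact sampler}
\begin{algorithmic}[1]
\Procedure{Round}{}
\State $s\gets\textsc{Scale}$
\State if $\textsc{Confirm}(s)=1$, \Return $\textsc{Attempt}(s)$ \label{line:fast}
\State query $w(y)$ for all $y\in\{0,1\}^\ell$ and compute $Z$ \label{line:slow}
\State if $s\ge Z/4$, \Return \fail
\State draw $y$ with probability $w(y)/Z$
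\State if $\textsc{Multiply}(\textsc{Excess}(s,y),\,2Z/w(y))=1$, \Return \fail \label{line:cancel}
\State \Return $y$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
There is a number $\lambda\ge1/27$, independent of $y$, such that \textsc{Round} returns each $y$ with probability exactly $\lambda\,\pi(y)$.
\end{lemma}

\begin{proof}
Strings of weight zero are never returned, so let $w(y)>0$. We condition on the value of $s$, and show that $y$ is then returned with probability $\lambda_s\pi(y)$, where $\lambda_s$ does not depend on $y$.

Suppose that $s$ is safe. Then a string can be returned only in Line~\ref{line:fast}. By Lemma~\ref{lem:attempt}, the claim holds with $\lambda_s=\theta_sZ/(16s)$.

Suppose that $s$ is not safe. Then $2s<Z/2$, so~\eqref{eq:scale} gives $\theta_s\le\beta\le1/4$. Let $A_s(y)$ be the probability that $\textsc{Attempt}(s)$ returns $y$. We use nothing about this number except that it lies in $[0,1]$. By Lemma~\ref{lem:invert}, the bias of $\textsc{Excess}(s,y)$ is
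\[
p=\frac{\theta_sA_s(y)}{2(1-\theta_s)} .
\]
The multiplier in Line~\ref{line:cancel} is $C=2/\pi(y)$. Since $\pi(y)\ge1/Z\ge2^{-L}$,
\[
Cp=\frac{\theta_sA_s(y)}{(1-\theta_s)\,\pi(y)}\le\frac{\beta\,2^L}{1-\beta}\le\frac13 .
\]
By Lemma~\ref{lem:multiply}, Line~\ref{line:cancel} fails with probability exactly $Cp$. Adding the contributions of the two branches, we find that $y$ is returned with probability
\[
\theta_sA_s(y)+(1-\theta_s)\,\pi(y)\left(1-\frac{\theta_sA_s(y)}{(1-\theta_s)\,\pi(y)}\right)=(1-\theta_s)\,\pi(y).
\]
So the claim holds with $\lambda_s=1-\theta_s$.

Let $\lambda=\E[\lambda_s]$. If $s\in[3Z/4,5Z/4]$, then $s$ is safe and $2s\ge5Z/4$. Hence $\theta_s\ge1-\beta$ and $\lambda_s\ge(1-\beta)/20$. By~\eqref{eq:scale}, we get $\lambda\ge(1-\beta)^2/20\ge1/27$.
\end{proof}

\begin{lemma}\label{lem:cost}
In expectation, \textsc{Round} makes $O(\ell\log\ell+b)$ count queries and $O(1)$ weight queries.
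\end{lemma}

\begin{proof}
Let $Q=\ell\log\ell+b$. For every $s$, the work up to and including Line~\ref{line:fast} takes $O(Q)$ count queries in expectation and at most one weight query. By Lemmas~\ref{lem:invert} and~\ref{lem:attempt}, the same bounds hold for one flip of $\textsc{Excess}(s,y)$, for every $s$ and $y$.

Line~\ref{line:slow} is reached only if one of the first two calls to \textsc{Scale} returns a value outside $[3Z/4,5Z/4]$. This has probability at most $2\beta=2^{-L-1}$. Conditioned on any such history, Line~\ref{line:slow} makes $2^\ell\le2^L$ weight queries. By Lemma~\ref{lem:multiply}, Line~\ref{line:cancel} flips \textsc{Excess} an expected $O(Z)=O(2^L)$ times. These lines therefore add $O(Q)$ count queries and $O(1)$ weight queries to the expected cost.
\end{proof}

\subsection{The Final Sampler}

The final sampler repeats \textsc{Round} independently until it returns a string.

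\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:round}, the output is $y$ with probability $\sum_{j\ge0}(1-\lambda)^j\lambda\pi(y)=\pi(y)$, and the expected number of rounds is at most $27$. The query bounds follow from Lemma~\ref{lem:cost} and Wald's identity.

For the running time, the proof of Lemma~\ref{lem:cost} also bounds the expected number of arithmetic operations and rational coin flips by a polynomial in $L$. All numbers involved have bit length polynomial in $L$ and the length of the answers, with one exception: stage $j$ of \textsc{Multiply} contributes further factors polynomial in $j$. That stage is reached with probability at most $e^{1-j}$, so these factors change the expected time only by a constant factor.
\end{proof}

\section{Proofs of Theorems~\ref{thm:equiv} and~\ref{thm:subgraph}}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Statement (b) clearly implies (a), and the converse is the theorem of Sinclair and Jerrum~\cite{SJ89}. If (d) holds with expected time at most $P(|I|)$, then stopping the sampler after $P(|I|)/\eta$ steps gives (c), by Markov's inequality.

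For the implication from (c) to (b), Jerrum, Valiant and Vazirani~\cite{JVV86} approximate the count from polynomially many uniform solutions of $I$ and of instances derived from it. If $\eta$ is a sufficiently small inverse polynomial, then the samples from (c) can be coupled with uniform ones so that all agree with probability close to $1$. Instances without a solution are recognized because the sampler, run with a time limit, returns no valid solution.

It remains to derive (d) from (b). Let $\ell=\ell(I)$; we may assume $\ell\ge2$. Let $w$ be the indicator function of the solutions of $I$. A weight query takes polynomial time. To answer a count query on $x$, we remove complete blocks from the front of $x$, and each time replace the current instance by the one given by $\psi$. If the new instance has the wrong solution length, it has no solutions and we answer $0$. If nothing is left of $x$, then $Z(x)$ is the number of solutions of the current instance. Otherwise, the rest of $x$ can be completed to a block in polynomially many ways, and $Z(x)$ is the sum of the solution counts of the resulting instances.

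In both cases, $Z(x)$ is a sum of polynomially many solution counts of instances of size at most $|I|$. We estimate each of them within $1\pm\varepsilon$, taking medians of FPRAS runs so that all estimates are accurate with probability at least $3/4$. With fresh random bits for each query, the answers on $x$ are independent samples from a fixed distribution. Theorem~\ref{thm:main} now gives (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subgraph}]
Let $k=|V(H)|$, and name the vertices of the input graph $G$ by strings of length $\lceil\log_2n\rceil$. A string of length $\ell=k\lceil\log_2n\rceil$ then describes a map defined on $V(H)$. We give it weight $1$ if it is an embedding of $H$ in $G$, and weight $0$ otherwise. After sorting the adjacency lists, a weight query takes time $\tilde O(1)$. Every copy of $H$ arises from the same number of embeddings, so it suffices to sample an embedding uniformly.

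A prefix $x$ determines lists $U_i\subseteq V(G)$ for $i\in V(H)$, and $Z(x)$ is the number of embeddings $f$ with $f(i)\in U_i$ for all $i$. We view each such $f$ as a hyperedge $\{(i,f(i)):i\in V(H)\}$ on the vertex set $\{(i,v):v\in U_i\}$. A colorful independence query to this hypergraph is a disjunction of $k!$ questions, each asking whether an embedding respects certain sublists $U_i'\subseteq U_i$.

We answer each question by color-coding~\cite{AYZ95}. Color the vertices of $G$ independently and uniformly with the elements of $V(H)$. Let $V_i$ be the set of vertices of $U'_i$ that receive color $i$, and run colorful $H$-detection on the subgraph induced by these classes. A fixed embedding that respects the sublists survives with probability $k^{-k}$. Polylogarithmically many colorings and majority votes therefore reduce the error probability below any fixed inverse polynomial in $n$.

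By Lemma~\ref{lem:dlm} with $\varepsilon=1/(4\ell)$, we can thus answer a count query correctly with probability at least $3/4$ in time $\tilde O(D(n,m)+n+m)$. We stop any run that exceeds this time and answer $0$, and we round the answers to $O(\ell)$ bits, starting from accuracy $\varepsilon/2$ to allow for the rounding. Since $\ell=O(\log n)$, Theorem~\ref{thm:main} completes the proof.
\end{proof}

In the query model of~\cite{FGP20}, the two samplers can be combined. Each constant-time trial of their sampler returns every copy with probability $(2m)^{-\rho(H)}$. We run up to $r=D(n,m)+n+m$ trials, and use Theorem~\ref{thm:subgraph} if all of them fail. The output is exactly uniform in both cases. With $A=(2m)^{\rho(H)}/\#H$, all trials fail with probability at most $e^{-r/A}$. Since $re^{-r/A}\le\min\{r,A\}$, the expected time is $\tilde O(\min\{m^{\rho(H)}/\#H,\ D(n,m)+n+m\})$.

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

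Part (i) uses the standard fact that a bounded number of coin flips can only produce probabilities that are polynomials in the bias.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Let $w_0$ be the indicator function of $\{0^\ell\}$. For $y\ne0^\ell$, let $w_y$ be that of $\{0^\ell,y\}$. Let $E_0$ denote the execution on $w_0$ in which all count queries are answered exactly, and let $r_y$ be the probability that $E_0$ makes a weight query at $y$.

Fix $y\ne0^\ell$ and $\theta\in[0,1]$. Run the algorithm on $w_y$, and answer each count query independently as follows. With probability $1-\theta$ we give the exact count for $w_y$, and with probability $\theta$ the exact count for $w_0$. There are at most $q$ queries, so
\[
g(\theta)=\Pr[\text{the output is }y]-\Pr[\text{the output is }0^\ell]
\]
is a polynomial in $\theta$. For $\theta\le1/4$ the answers form a valid count oracle for $w_y$, and hence $g(\theta)=0$. It follows that $g(1)=0$.

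For $\theta=1$, the execution coincides with $E_0$ until a weight query is made at $y$. The execution $E_0$ never outputs $y$, and it outputs $0^\ell$ with probability at least $1/2$. Thus $0=g(1)\le r_y-(1/2-r_y)$, which gives $r_y\ge1/4$. Summing over $y$, we obtain $q\ge\sum_{y\ne0^\ell}r_y\ge(2^\ell-1)/4$.
\end{proof}

For part (ii), a change-of-measure argument shows that an exact algorithm can rarely output one of the samples it has seen.

\begin{lemma}\label{lem:seen}
Consider an algorithm as in Theorem~\ref{thm:lower}(ii). Suppose that it makes at most $Q$ queries in expectation when the set is $S$ and all $\mu_k$ are uniform on $S$. Then, on this input, its output is one of the samples it drew with probability at most $Q/M$.
\end{lemma}

\begin{proof}
All expectations refer to the input in the statement. Let $Y$ be the output, let $N_k$ be the number of samples drawn from $\mu_k$, and let $N_{k,y}$ be the number of those that equal $y$. Fix $k$ and $y\in S$, and put
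\[
a=\E[N_k\mid Y=y],\qquad a'=\E[N_{k,y}\mid Y=y].
\]
Both numbers are finite.

For $0<t\le2^{-k}/M$, change $\mu_k$ so that $y$ has probability $(1+t(M-1))/M$ and every other element of $S$ has probability $(1-t)/M$. The result is again a valid input. The change multiplies the probability of each halting execution by
\[
\Lambda=(1+t(M-1))^{N_{k,y}}\,(1-t)^{N_k-N_{k,y}} .
\]
The algorithm outputs $y$ with probability $1/M$ on both inputs, so $\E[\Lambda\mid Y=y]=1$. By Jensen's inequality,
\[
a'\ln(1+t(M-1))+(a-a')\ln(1-t)=\E[\ln\Lambda\mid Y=y]\le0 .
\]
Dividing by $t$ and letting $t\to0$ gives $Ma'\le a$. We sum over $k$ and average over $y$ to get $M\cdot\E[\sum_kN_{k,Y}]\le\E[\sum_kN_k]\le Q$. The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Suppose that the algorithm makes at most $Q=M/20$ queries in expectation on every input. Choose $S$ uniformly among the sets of size $M$, and let all $\mu_k$ be uniform on $S$. A \emph{guess} is a membership query or an output that names a string not previously drawn as a sample. A guess \emph{succeeds} if this string lies in $S$.

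The output always lies in $S$. Hence at least one of the following events occurs.
\begin{enumerate}
\item The output is one of the samples. By Lemma~\ref{lem:seen}, this has probability at most $1/20$.
\item The algorithm makes more than $4Q$ queries. This has probability at most $1/4$.
\item The algorithm makes at most $4Q$ queries, and one of its guesses succeeds.
\end{enumerate}
Before the first successful guess, $S$ is uniform among the sets of size $M$ that contain the samples and avoid the earlier guesses. After at most $4Q$ queries, the next guess therefore succeeds with probability at most $M/(M^2-4Q)$. Since $M\ge8$, the third event has probability at most
\[
\frac{(4Q+1)M}{M^2-4Q}=\frac{M+5}{5M-1}\le\frac13 .
\]
The three bounds add up to less than $1$, which is a contradiction.
\end{proof}

\begin{thebibliography}{GLMP24}

\bibitem[ACJR21]{ACJR21}
Marcelo Arenas, Luis Alberto Croquevielle, Rajesh Jayaram, and Cristian Riveros.
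\newblock \#NFA admits an FPRAS: Efficient enumeration, counting, and uniform generation for logspace classes.
\newblock {\em Journal of the ACM}, 68(6), 2021.

\bibitem[AKK19]{AKK19}
Sepehr Assadi, Michael Kapralov, and Sanjeev Khanna.
\newblock A simple sublinear-time algorithm for counting arbitrary subgraphs via edge sampling.
\newblock In {\em ITCS}, 2019.

\bibitem[AYZ95]{AYZ95}
Noga Alon, Raphael Yuster, and Uri Zwick.
\newblock Color-coding.
\newblock {\em Journal of the ACM}, 42(4), 1995.

\bibitem[BGP00]{BGP00}
Mihir Bellare, Oded Goldreich, and Erez Petrank.
\newblock Uniform generation of NP-witnesses using an NP-oracle.
\newblock {\em Information and Computation}, 163(2), 2000.

\bibitem[DLM22]{DLM22}
Holger Dell, John Lapinskas, and Kitty Meeks.
\newblock Approximately counting and sampling small witnesses using a colorful decision oracle.
\newblock {\em SIAM Journal on Computing}, 51(4), 2022.

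\bibitem[ENT23]{ENT23}
Talya Eden, Shyam Narayanan, and Jakub T\v{e}tek.
\newblock Sampling an edge in sublinear time exactly and optimally.
\newblock In {\em SOSA}, 2023.

\bibitem[FGP20]{FGP20}
Hendrik Fichtenberger, Mingze Gao, and Pan Peng.
\newblock Sampling arbitrary subgraphs exactly uniformly in sublinear time.
\newblock In {\em ICALP}, 2020. arXiv:2005.01861.

\bibitem[GJL19]{GJL19}
Heng Guo, Mark Jerrum, and Jingcheng Liu.
\newblock Uniform sampling through the Lov\'asz local lemma.
\newblock {\em Journal of the ACM}, 66(3), 2019.

\bibitem[GLMP24]{GLMP24}
Andreas G\"obel, Jingcheng Liu, Pasin Manurangsi, and Marcus Pappik.
\newblock Perfect sampling from rapid mixing.
\newblock arXiv preprint, 2024.

\bibitem[Hub16]{Hub16}
Mark Huber.
\newblock Nearly optimal Bernoulli factories for linear functions.
\newblock {\em Combinatorics, Probability and Computing}, 25(4), 2016.

\bibitem[Hub17]{Hub17}
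Mark Huber.
\newblock Optimal linear Bernoulli factories for small mean problems.
\newblock {\em Methodology and Computing in Applied Probability}, 19, 2017.

\bibitem[JSV04]{JSV04}
Mark Jerrum, Alistair Sinclair, and Eric Vigoda.
\newblock A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries.
\newblock {\em Journal of the ACM}, 51(4), 2004.

\bibitem[JVV86]{JVV86}
Mark Jerrum, Leslie Valiant, and Vijay Vazirani.
\newblock Random generation of combinatorial structures from a uniform distribution.
\newblock {\em Theoretical Computer Science}, 43, 1986.

\bibitem[KO94]{KO94}
Michael Keane and George O'Brien.
\newblock A Bernoulli factory.
\newblock {\em ACM Transactions on Modeling and Computer Simulation}, 4(2), 1994.

\bibitem[MdC24]{MdC24}
Kuldeep Meel and Alexis de Colnet.
\newblock \#CFG and \#DNNF admit FPRAS.
\newblock arXiv preprint, 2024.

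\bibitem[NP05]{NP05}
\c{S}erban Nacu and Yuval Peres.
\newblock Fast simulation of new coins from old.
\newblock {\em Annals of Applied Probability}, 15(1A), 2005.

\bibitem[Ope26]{Ope26}
OpenAI.
\newblock Exact uniform sampling of contingency tables with arbitrary margins.
\newblock Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem[PW96]{PW96}
James Propp and David Wilson.
\newblock Exact sampling with coupled Markov chains and applications to statistical mechanics.
\newblock {\em Random Structures \& Algorithms}, 9(1--2), 1996.

\bibitem[SJ89]{SJ89}
Alistair Sinclair and Mark Jerrum.
\newblock Approximate counting, uniform generation and rapidly mixing Markov chains.
\newblock {\em Information and Computation}, 82(1), 1989.

\end{thebibliography}
\end{document}
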